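# Decoupling for all smooth manifolds, and ℓ² decoupling for all smooth convex hypersurfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We remove the curvature hypotheses from the two Bourgain–Demeter decoupling theorems, in every dimension. Every smooth $d$-dimensional graph, of any codimension, has an $\ell^p$ decoupling into flat boxes for $2\le p\le 2+4/d$, with the same constant as the hyperbolic paraboloid. This settles conjectures of Guth–Maldague–Oh and Li–Yang. Every smooth convex hypersurface has an $\ell^2$ decoupling into its natural caps in the same range. As a consequence, the Stein–Tomas theorem with affine surface measure holds on every smooth convex hypersurface, up to the endpoint.

## 1. Introduction

Put $Q=[-1,1]^d$, $p_d=2+4/d$ and $\gamma=\frac12-\frac1p$. Write $\operatorname{spec}f$ for the support of $\hat f$. For $\phi:\mathbb R^d\to\mathbb R^m$ and $S\subset\mathbb R^d$, let
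$$N^\phi_\delta(S)=\{(\xi,\tau):\xi\in S,\ |\tau-\phi(\xi)|\le\delta\},\qquad [\phi]_S=\sup_{\xi,\eta\in S}|\phi(\eta)-\phi(\xi)-\nabla\phi(\xi)(\eta-\xi)|.$$
The set $S$ is *$\delta$-flat* if $[\phi]_S\le\delta$. A *box* is a set $\omega=c+TQ$ with $T$ invertible. Its *width* is the least singular value of $T$, and $A\omega=c+ATQ$.

### Previous results

For hypersurfaces with nonzero Gaussian curvature, Bourgain and Demeter [2] proved $\ell^p(L^p)$ decoupling into $\delta^{1/2}$-cubes, with constant $\delta^{-d\gamma/2-\varepsilon}$, for $2\le p\le p_d$. When the Hessian is definite they proved $\ell^2$ decoupling with constant $\delta^{-\varepsilon}$ [1]. Oh [14] showed that, in odd ambient dimensions, the $\ell^p$ theorem also follows from lower-dimensional restriction estimates.

Bourgain, Demeter and Kemp [3] asked for decoupling into flat pieces with no curvature assumption. The known results for hypersurfaces are as follows.

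* The case $d=1$ is due to Yang [17]. Roy [16] treated arbitrary convex curves.
* The case $d=2$ is due to Li and Yang [10], including $\ell^2$ decoupling for convex surfaces.
* Guth, Maldague and Oh [6] proved an $\ell^2$ version with overlapping boxes for $d=2$ and showed that it fails for hyperbolic paraboloids when $d\ge3$. They conjectured the $\ell^p$ version in all dimensions [6, Conjecture 1.7].
* Li and Yang [11] proved the $\ell^p$ version for $d=3$, and for homogeneous polynomials when $d=4$. They conjectured a version uniform over polynomials, called $U(d)$. Their proof uses a classification of polynomials with identically vanishing Hessian determinant, and they left $d\ge4$ open.

For degenerate convex hypersurfaces with $d\ge3$, we know of $\ell^2$ results only for special families, such as cones [1] and the finite type phases of [5].

### New results

**Theorem 1.** *Let $d,m\ge1$, $\phi\in C^\infty(2Q;\mathbb R^m)$ and $\varepsilon>0$. For all small $\delta$ there is a cover $\mathcal R$ of $Q$ by $\delta$-flat boxes in $2Q$ with properties (a) and (b).*

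*(a) Each box has width at least $\delta$. Moreover $\sum_\omega 1_{A\omega}\lesssim_A1$ for every $A\ge1$, and $\#\mathcal R\lesssim\delta^{-d/2-\varepsilon}$.*

*(b) If $2\le p\le p_d$ and $\operatorname{spec}f_\omega\subset N^\phi_\delta(\omega)$, then*
$$\Big\|\sum_\omega f_\omega\Big\|_p\lesssim\delta^{-\varepsilon}\Big(\sum_\omega\min\big(|\omega|^{-1},\delta^{-d/2}\big)^{p\gamma}\|f_\omega\|_p^p\Big)^{1/p}\le\delta^{-\frac d2\gamma-\varepsilon}\Big(\sum_\omega\|f_\omega\|_p^p\Big)^{1/p}.$$

*(c) There is also a partition of $Q$ into $O(\delta^{-d/2-\varepsilon})$ $\delta$-flat convex polytopes $\theta$ such that, for the same $p$,*
$$\|f\|_p\lesssim\delta^{-\frac d2\gamma-\varepsilon}\Big(\sum_\theta\|f_\theta\|_p^p\Big)^{1/p}\qquad\text{whenever }\operatorname{spec}f\subset N^\phi_\delta(Q).$$
*Here $f_\theta$ is the Fourier restriction of $f$ to $\theta\times\mathbb R^m$.*

*The constants depend on $\phi$ only through $\|\phi\|_{C^k}$ with $k=k(d,\varepsilon)$.*

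The range of $p$ is sharp for the paraboloid. Suppose $m=1$ and $\det\nabla^2\phi\not\equiv0$ on $Q$. Then Lemma 12 shows that every flat cover has $\gtrsim\delta^{-d/2+\varepsilon}$ boxes. So our cover is essentially minimal, and (b) has the optimal constant $\delta^{-\varepsilon}(\#\mathcal R)^\gamma$.

When the determinant vanishes identically, we do not claim that the cover is minimal. Section 5.5 deduces the conjectures of [6] and [11], in their stated form, for every $\phi$.

Next let $\Omega\subset\mathbb R^d$ be a compact convex body. Let $\phi$ be real-valued, smooth near $\Omega$, and convex on $\Omega$. Put
$$D(\xi,\eta)=\phi(\eta)-\phi(\xi)-\nabla\phi(\xi)\cdot(\eta-\xi),\qquad \Delta(\xi,\eta)=D(\xi,\eta)+D(\eta,\xi),$$
and define the convex *sections* $S(\xi,t)=\{\eta\in\Omega:D(\xi,\eta)\le t\}$. Call $X\subset\Omega$ a *$\delta$-packing* if $\Delta(\xi,\xi')\ge\delta$ for distinct $\xi,\xi'\in X$. If $X$ is maximal, the sections $S(\xi,\delta)$, $\xi\in X$, cover $\Omega$.

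**Theorem 2.** *Let $0<\delta\le1$, let $X$ be any $\delta$-packing, and suppose $\operatorname{spec}f_\xi\subset N^\phi_\delta(S(\xi,\delta))$. For $2\le p\le p_d$ and $\varepsilon>0$,*
$$\Big\|\sum_{\xi\in X}f_\xi\Big\|_p\lesssim\delta^{-\varepsilon}\Big(\sum_{\xi\in X}\|f_\xi\|_p^2\Big)^{1/2}.$$

No strict convexity or finite type condition is assumed.

For the application, let $d\mu=|\det\nabla^2\phi|^{1/(d+2)}d\xi$ be affine surface measure, and let
$$Ef(x,t)=\int_\Omega f(\xi)e^{2\pi i(x\cdot\xi+t\phi(\xi))}\,d\mu(\xi).$$

**Corollary 3.** *(a) If $\phi$ is smooth and convex on $\Omega$, then $\|Ef\|_{L^p(\mathbb R^{d+1})}\lesssim\|f\|_{L^2(\mu)}$ for all $p>p_d$. At the endpoint, $\|Ef\|_{L^{p_d}(B_R)}\lesssim R^\varepsilon\|f\|_{L^2(\mu)}$ on balls of radius $R\ge1$.*

*(b) If $\Omega=Q$ and $\phi\in C^\infty(2Q)$ is arbitrary, then $\|Ef\|_{L^{p_d}(B_R)}\lesssim R^\varepsilon\|f\|_{L^{p_d}(\mu)}$.*

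By Knapp's example, the global estimate in (a) fails for $p<p_d$ unless $\mu=0$. For $d=2$ the corollary is due to Li [9], who does not need convexity. Oberlin [13] proved uniform affine restriction estimates in higher dimensions in a smaller range.

### Method

The only decoupling input is [1, 2]. From Li and Yang [10, 11, 12] we take the reduction to polynomials, and the idea of treating a degenerate locus by the theorem in one dimension less. We add three ingredients.

1. We decouple envelopes of families of hyperplanes (Lemma 4), using the iteration of Pramanik and Seeger [15]. This handles every polynomial whose Hessian has almost constant rank, with no classification (Lemma 5).
2. We predict the shape of the box through each point by a semialgebraic algorithm. A convexity inequality of Kempf–Ness type [8] bounds the cost of the algorithm and gives the exponent $d/2$ (Lemma 7).
3. For Theorem 2 the given caps must be grouped without being cut at many scales. We achieve this by stratifying the set of tangent hyperplanes and using compactness (Lemma 11).

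## 2. Conventions

In Sections 4 and 5 we assume $0<\varepsilon<1/(10d)$ and $2\le p\le p_d$, and we write $\beta=p\gamma$. Implicit constants may depend on $d,m,p,\varepsilon$ and on the degree bound $k$. In exponents such as $C\varepsilon$, the constant depends only on $d$. The constructions do not depend on $p$.

We assume that scale parameters are small in terms of these data. When checking a property involving a dilation factor $A$, we may also assume that they are small in terms of $A$, since otherwise there are only $O_A(1)$ boxes. The unit ball is denoted by $\mathbb B$.

Let $\Phi=(P_1,\dots,P_m)$ be a polynomial map of degree at most $k$, and let $\omega=c+TQ$. Equivalence of norms on polynomials modulo affine maps gives
$$[\Phi]_\omega\approx\inf_{L\text{ affine}}\sup_\omega|\Phi-L|\approx\max_j\sup_{\xi\in\omega}\|T^*\nabla^2P_j(\xi)T\|,\qquad[\Phi]_{A\omega}\lesssim_A[\Phi]_\omega.\tag{2.1}$$

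A family of boxes is *admissible in* a box $\omega_0$ if its members lie in $O(1)\omega_0$ and $\sum1_{A\omega}\lesssim_A1$ for all $A$. It *decouples $\Phi$ at scale $g$ with weights $W_\omega$* if, for every $A\ge1$,
$$\Big\|\sum f_\omega\Big\|_p^p\lesssim_A\sum W_\omega\|f_\omega\|_p^p\qquad\text{whenever }\operatorname{spec}f_\omega\subset N^\Phi_{Ag}(A\omega).$$

This notion is invariant under affine changes of $\xi$, under adding affine maps to $\Phi$, and under multiplying $\Phi$ and $g$ by the same positive number. It persists when $g$ decreases and, by Fubini's theorem, when components are added to $\Phi$. We use two further rules.

* **Unions.** Taking the union of $n$ families multiplies the weights by at most $n^p$.
* **Refinement.** Replace each $\omega$ by a family that is admissible in $\omega$ and decouples $\Phi$ at the same scale. Then admissibility is preserved and the weights multiply. Indeed, a child $\omega'$ satisfies $A\omega'\subset O(A)\omega$.

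We use refinement only $O(1)$ times in succession.

Finally, decoupling inequalities pull back under any affine map $\pi(\zeta)=\pi_0\zeta+b$. An inequality for spectra in neighbourhoods of sets $S_j$ implies the same inequality for compact spectra in $\pi^{-1}(S_j)$. To see this, apply it in $y$ to $f_j(x+\pi_0^*y)e^{2\pi ib\cdot y}\psi(y)$, where $\psi$ has tiny spectrum, and integrate the $p$th power in $x$.

## 3. Envelopes of hyperplanes

We use the theorems of Bourgain and Demeter in the following form. Let $J$ be an $r\times r$ diagonal matrix with entries $\pm1$. Tile a unit cube by cubes $I$ of side $\kappa^{1/2}$, and let $\operatorname{spec}f_I$ lie within $O(\kappa)$ of $\{(w,\frac12Jw\cdot w):w\in I\}$. For $2\le p\le p_r$,
$$\Big\|\sum f_I\Big\|_p\le C_\varepsilon\kappa^{-\varepsilon/4}\kappa^{-r\gamma/2}\Big(\sum\|f_I\|_p^p\Big)^{1/p}.\tag{3.1}$$
If $J$ is the identity, the right side may be replaced by $C_\varepsilon\kappa^{-\varepsilon/4}(\sum\|f_I\|_p^2)^{1/2}$.

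**Lemma 4.** *Let $2\le p\le p_r$ and $\varepsilon>0$. There is $\kappa=\kappa(r,p,\varepsilon)>0$ with the following property. Let $\ell(u,\zeta)$ be $C^2$ in $u\in[-1,1]^r$ and affine in $\zeta\in\mathbb R^n$. Let $U\subset[-1,1]^r$ be $\sigma$-separated, where $\sigma\le1\le M$. Suppose that for $u\in U$ every $\zeta\in\operatorname{spec}f_u$ satisfies*
$$|\ell(u,\zeta)|\le M^2\sigma^2,\qquad|\nabla_u\ell(u,\zeta)|\le M\sigma,\qquad\sup_{v\in[-1,1]^r}\|\nabla_u^2\ell(v,\zeta)-J\|\le\kappa,$$
*and that these spectra are compact. Then*
$$\Big\|\sum f_u\Big\|_p\lesssim M^r\sigma^{-\varepsilon-r\gamma}\Big(\sum\|f_u\|_p^p\Big)^{1/p}.$$
*If $J$ is the identity, the right side may be replaced by $M^r\sigma^{-\varepsilon}(\sum\|f_u\|_p^2)^{1/2}$.*

*Proof.* Consider a subcube of $[-1,1]^r$ with centre $u_0$ and side $s\ge M\sigma/\kappa$. Define the affine map
$$\pi(\zeta)=\big(-s^{-1}J\nabla_u\ell(u_0,\zeta),\ s^{-2}\ell(u_0,\zeta)\big).$$
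Let $u=u_0+sw\in U$ lie in the subcube and let $\zeta\in\operatorname{spec}f_u$. Taylor expansion about $u$ gives
$$\pi(\zeta)=(w,\tfrac12Jw\cdot w)+O_r(\kappa).$$

Fix $\kappa\le1/4$ to be a power of $1/4$ so small that $C_\varepsilon\le\kappa^{-\varepsilon/4}$. The pullback of (3.1) decouples the sum over the subcube into sums over cubes of side $\kappa^{1/2}s$, at cost $(\kappa^{1/2})^{-\varepsilon-r\gamma}$.

Start with $s=2$ and iterate until $s<M\sigma/\kappa$. If this takes $i$ steps, then $\kappa^{i/2}\ge\sigma$, so the total cost is at most $\sigma^{-\varepsilon-r\gamma}$. Each final cube contains $O(M^r)$ points of $U$, and the triangle inequality finishes the proof. The $\ell^2$ case is identical. ∎

## 4. Hessians of almost constant rank

Two symmetric convex bodies are *comparable* if each lies in a bounded dilate of the other.

**Lemma 5.** *Let $1\le r\le d$, let $\sigma$ be small, and put $\rho=\sigma^\varepsilon$ and $a=\sigma^{\varepsilon^2}$. Let $P$ be a real polynomial of degree at most $k$, with Hessian $H$. Suppose that at each point of $Q$ the singular values $s_1\ge\dots\ge s_d$ of $H$ satisfy*
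$$s_1\lesssim1,\qquad s_r\gtrsim a,\qquad s_{r+1}\lesssim\sigma^3\qquad(s_{d+1}:=0).$$
*Then $Q$ has an admissible cover that decouples $P$ at scale $\sigma^3$ with weights $\sigma^{-r\beta-C\varepsilon}$. Each box $\omega$ satisfies $2\omega\subset2Q$. Up to translation it is comparable to $\rho\big(\sigma\mathbb B+(V_\omega\cap\mathbb B)\big)$, where $V_\omega$ is a $(d-r)$-dimensional subspace with*
$$|H(\xi)v|\lesssim\sigma\rho|v|\qquad(v\in V_\omega,\ \xi\in2\omega).\tag{4.1}$$

*Proof.* By the union rule it suffices to cover one cube of side $\rho$ centred in $Q$. Translate its centre to $0$. Rotate so that $H(0)$ is diagonal, with the $r$ eigenvalues of largest modulus first. Write $\xi=(x,y)\in\mathbb R^r\times\mathbb R^{d-r}$.

On the ball $|\xi|\le a^2$ we have $\|P_{xx}^{-1}\|\lesssim a^{-1}$ and $\|P_{xy}\|\lesssim|\xi|$. Put
$$B=-P_{xx}^{-1}P_{xy},\qquad S=P_{yy}+P_{yx}B.$$
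Then $\|B\|\lesssim a$ and $\|\nabla B\|\lesssim a^{-1}$ on this ball. The minors of $H$ of order $r+1$ are polynomials of size $O(\sigma^3)$ on the original cube $Q$, so their derivatives are also $O(\sigma^3)$. Each entry of $S$ is such a minor divided by $\det P_{xx}$. Hence $S$ and $\nabla S$ are $O(\eta)$ on the ball, where $\eta=a^{-2r}\sigma^3$.

*Step 1: the gradient is almost constant on planes.* This is a quantitative form of a classical fact about developable hypersurfaces [7].

Fix $|y|\lesssim_A\rho$ and consider the vector field $v(\xi)=(B(\xi)y,y)$. Then $Hv=(0,Sy)$. Differentiating in a direction $w$ gives
$$\nabla^3P(w,v,\cdot)+H\partial_wv=O(\eta|w|).\tag{4.2}$$
The $y$-component of $\partial_wv$ vanishes, so $\partial_wv\cdot Hv=0$. Pairing (4.2) with $v$ therefore gives $\nabla^3P(w,v,v)=O(\eta|w|)$ for every $w$.

Now take $w=v$ in (4.2). By symmetry of $\nabla^3P$ we obtain $H\partial_vv=O(\eta)$. Inverting $P_{xx}$ gives $\partial_vv=O(\eta/a)$.

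Let $\xi_u=(u,0)$ with $|u|\lesssim\rho$, and put $B_u=B(\xi_u)$. For unit time, the integral curve of $v$ from $\xi_u$ stays in the ball and within $O(\eta/a)$ of the straight path with velocity $v(\xi_u)$. Along the curve, $\nabla P$ has derivative $Hv=O(\eta)$. Since $\eta/a\le\sigma^{5/2}$,
$$\nabla P(u+B_uy,y)=\nabla P(\xi_u)+O(\sigma^{5/2})\qquad(|y|\lesssim_A\rho).\tag{4.3}$$

*Step 2: the boxes.* For $u\in\sigma\rho\mathbb Z^r$ with $|u|\le C\rho$, set
$$\omega_u=\{(u+x+B_uy,\,y):|x|_\infty\le C\sigma\rho,\ |y|_\infty\le C\rho\},\qquad V_{\omega_u}=\{(B_uy,y):y\in\mathbb R^{d-r}\}.$$
For fixed $|y|\lesssim_A\rho$, the map $u\mapsto B_uy$ vanishes at $0$ and has Lipschitz constant $O_A(\rho/a)\le\frac12$. Thus $u\mapsto u+B_uy$ is bi-Lipschitz, and can be inverted on the required ball by the contraction principle. It follows that the $\omega_u$ cover our cube and that the $A\omega_u$ have bounded overlap.

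The error in (4.3) is a polynomial in $y$, so its $y$-derivatives are $O(\sigma^{5/2}/\rho)$. This proves (4.1) at points with $x=0$. Since $H$ is Lipschitz, (4.1) follows on $2\omega_u$.

*Step 3: decoupling.* Let
$$\ell(u,\xi,\tau)=\tau-P(\xi_u)-\nabla P(\xi_u)\cdot(\xi-\xi_u).$$
On $N^P_{A\sigma^3}(A\omega_u)$, (4.3) and Taylor's theorem give $\ell=O_A(\sigma^2\rho^2)$. With $\xi=(u+x+B_uy,y)$, direct differentiation gives
$$\nabla_u\ell=-\big(H(\xi_u)(\xi-\xi_u)\big)_x=-P_{xx}(\xi_u)x=O_A(\sigma\rho).$$
For all $|u|,|\xi|\lesssim_A\rho a^{-1/2}$ we also have $\nabla_u^2\ell=P_{xx}(0)+O_A(\rho a^{-1/2})$.

Substitute $u=C'\rho|P_{xx}(0)|^{-1/2}u'$ with $C'$ large, and divide $\ell$ by $(C'\rho)^2$. The Hessian in $u'\in[-1,1]^r$ becomes $J+O_A(\rho a^{-3/2})$, which is within $\kappa$ of $J$. The lattice points become $c\sigma a^{1/2}$-separated points of $[-1,1]^r$. Lemma 4 applies with $M=O_A(a^{-1})$ and gives the stated weights. ∎

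## 5. Proof of Theorem 1

Write $W(\omega,g)=\min(|\omega|^{-1},g^{-d/2})^\beta$.

**Proposition 6.** *Let $\Phi:\mathbb R^d\to\mathbb R^m$ have degree at most $k$ and satisfy $[\Phi]_Q\lesssim1$. Let $0<\delta\le1$. Then $Q$ has an admissible cover by boxes of width $\gtrsim\delta$ with $[\Phi]_\omega\lesssim\delta$, which decouples $\Phi$ at scale $\delta$ with weights $\delta^{-\varepsilon}W(\omega,\delta)$.*

We induct on $d$, for all $m,k,\varepsilon$ simultaneously. The case $d=0$ is trivial, with one box.

For small $h$, call a family admissible in $Q$ an *$h$-step* if there are numbers $g_\omega\in[h^{C_1},h^{c_1}]$ such that:

* each $\omega$ has width $\gtrsim g_\omega$ and satisfies $[\Phi]_\omega\lesssim g_\omega$;
* the family decouples $\Phi$ at scale $h^{C_1}$ with weights $g_\omega^{-C\varepsilon}W(\omega,g_\omega)$.

Here $c_1,C_1>0$ depend only on $d,m,k,\varepsilon$. A union of $O(1)$ $h$-steps is an $h$-step. We shall cover $Q$ by an $h$-step and then iterate.

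### 5.1 A pointwise algorithm

Dividing $\Phi$ by a constant, assume that the Hessians $H_j=\nabla^2P_j$ have norm at most $1$ on $2Q$. Put $h_i=h^{(\varepsilon^2/3)^i}$ for $0\le i\le d$. The $d$ intervals $(h_i^3,h_i^{\varepsilon^2})$, $0\le i<d$, are disjoint and lie below $h_d$.

Fix $\xi\in2Q$ and let $T_0=I$. Given $T_n$, put
$$v_n=|\det T_n|,\qquad g_n=(h^{1/\varepsilon}v_n)^{2(1-\varepsilon)/d}.$$
**Stop** if $\max_j\|T_n^*H_j(\xi)T_n\|\le g_n$. Otherwise proceed as follows.

1. Let $j_n$ be the first index attaining the maximum, and put $M_n=T_n^*H_{j_n}(\xi)T_n$. Let $\lambda_n$ be the smallest number of the form $h_d^{\,l}$, $l\in\mathbb Z$, with $\lambda_n\ge\|M_n\|$.
2. The largest singular value of $M_n/\lambda_n$ exceeds $h_d$. So one of the $d$ intervals contains no singular value of $M_n/\lambda_n$. Let $\sigma_n=h_i$ for the first such interval.
3. Let $\Pi_n$ be the spectral projection of $M_n$ onto the eigenvalues of modulus at least $\lambda_n\sigma_n^{\varepsilon^2}$. Let $r_n\ge1$ be its rank. The other eigenvalues have modulus at most $\lambda_n\sigma_n^3$.
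4. Set $T_{n+1}=T_n(\sigma_n\Pi_n+I-\Pi_n)$.

Thus $\|T_n\|\le1$ and $v_{n+1}=\sigma_n^{r_n}v_n$.

**Lemma 7.** *The algorithm stops at a time $N=O(1)$. Moreover $v_N\ge h^{C/\varepsilon^2}$ and $\|T_N^{-1}\|\lesssim h^{-2}g_N^{-1}$.*

*Proof.* We first record a matrix inequality. Let $Z\ne0$ and $Y$ be real symmetric matrices. Let $e$ be a unit eigenvector of $Z$ whose eigenvalue has maximal modulus. Then
$$\|\exp(Y)Z\exp(Y)\|\ge\|Z\|\exp(2\langle Ye,e\rangle).\tag{5.1}$$
Indeed, $z\mapsto\log\|\exp(zY)Z\exp(zY)\|$ is convex on $\mathbb R$ by the three lines theorem. Testing against $e$ shows that its right derivative at $0$ is at least $2\langle Ye,e\rangle$.

Put $L=\log(1/h)$ and $V_n=\log(1/v_n)$. Define
$$\mathcal E(T)=\tfrac14\operatorname{tr}\big((\log T^*T)^2\big).$$
This is the sum of the squared logarithms of the singular values of $T$. By Cauchy–Schwarz, $\mathcal E(T_n)\ge V_n^2/d$.

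Interpolate step $n$ by
$$T(t)=T_n(e^{-t}\Pi_n+I-\Pi_n),\qquad0\le t\le\log(1/\sigma_n).$$
Put $G=T(t)^*T(t)$ and $M=T(t)^*H_{j_n}T(t)$. Since $G'=-\Pi_nG-G\Pi_n$,
$$\frac d{dt}\mathcal E(T(t))=-\operatorname{tr}(\Pi_n\log G).$$

Throughout this interval, the range of $\Pi_n$ is spanned by eigenvectors for the $r_n$ eigenvalues of $M$ of largest modulus. Each of these has modulus at least $\lambda_n\sigma_n^3\ge\lambda_nh^3$.

Apply (5.1) on the exterior power $\Lambda^{r_n}\mathbb R^d$. Take $Z=\Lambda^{r_n}M$ and $\exp(Y)=\Lambda^{r_n}G^{-1/2}$, and let $e$ be the unit $r_n$-vector of the range of $\Pi_n$. Then $2\langle Ye,e\rangle=-\operatorname{tr}(\Pi_n\log G)$. The matrix $G^{-1/2}MG^{-1/2}$ is orthogonally conjugate to $H_{j_n}$, so the left side of (5.1) is at most $1$. Therefore
$$-\operatorname{tr}(\Pi_n\log G)\le r_n\big(\log(1/\lambda_n)+3L\big).$$

Integrate in $t$ and use $\lambda_n>g_n$:
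$$\mathcal E(T_{n+1})-\mathcal E(T_n)\le(V_{n+1}-V_n)\Big(\frac{2(1-\varepsilon)}dV_n+\frac{CL}\varepsilon\Big).$$
Summing up to any time $N$ that the algorithm reaches gives
$$\frac{V_N^2}d\le\frac{(1-\varepsilon)V_N^2}d+\frac{CLV_N}\varepsilon.$$
Hence $V_N\le CL/\varepsilon^2$. Each step increases $V_n$ by at least $(\varepsilon^2/3)^dL$, so there are $O(1)$ steps.

For the last claim, note that
$$\|\Pi_nT_n^{-1}\|\le(\lambda_n\sigma_n^{\varepsilon^2})^{-1}\|M_nT_n^{-1}\|=(\lambda_n\sigma_n^{\varepsilon^2})^{-1}\|T_n^*H_{j_n}\|\le(g_Nh)^{-1}.$$
Thus $\|T_{n+1}^{-1}\|\le\|T_n^{-1}\|+h^{-2}g_N^{-1}$. ∎

### 5.2 Away from a variety

**Lemma 8.** *There are a polynomial $q$ of degree $O(1)$ with $\sup_Q|q|=1$, and an $h$-step covering $\{\xi\in Q:|q(\xi)|>h\}$.*

*Proof.* Call $(j_n,\lambda_n,\sigma_n,r_n)_{n<N}$ the *itinerary* of $\xi$. By Lemma 7 and the bounds $g_N<\lambda_n\le1$, there are $O(1)$ itineraries.

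Having a given itinerary is a first-order condition of bounded length on $\xi$. The coefficients of $\Phi$ and the powers of $h$ enter only as real parameters. By the Tarski–Seidenberg theorem [4], the itinerary is determined by the signs of $O(1)$ polynomials in $\xi$ of degree $O(1)$. Let $q$ be the normalized product of those that are not identically zero.

Cover $Q$ by a grid of translates of $h^2Q$. If the double of a grid cube meets $\{q=0\}$, then $|q|\le h$ on that cube, and we discard it. Fix any other cube. The itinerary is constant on its double, and hence so are $v_n$ and $g_n$. Put
$$R_n=h^2\prod_{i<n}\sigma_i^\varepsilon.$$

We construct admissible covers $\mathcal R_0,\dots,\mathcal R_N$ of this cube. For every $\omega=c+SQ\in\mathcal R_n$, the box $2\omega$ will lie in the doubled cube, and
$$S=R_nT_n(\xi)K(\xi),\qquad\|K(\xi)^{\pm1}\|\lesssim1,\qquad\text{for all }\xi\in2\omega.\tag{5.2}$$
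Let $\mathcal R_0$ consist of the cube itself.

Given $\omega\in\mathcal R_n$ with $n<N$, consider the polynomial $z\mapsto P_{j_n}(c+Sz)/(R_n^2\lambda_n)$. Its Hessian is $K^*(M_n/\lambda_n)K$. So it satisfies the hypotheses of Lemma 5 with $r=r_n$ and $\sigma=\sigma_n$. Use that lemma to subdivide $\omega$.

Let $\omega'$ be a child, with associated subspace $V$, and let $\xi\in2\omega'\subset2\omega$. By (4.1),
$$|\Pi_n(\xi)K(\xi)v|\le\sigma_n^{-\varepsilon^2}\lambda_n^{-1}|M_n(\xi)K(\xi)v|\lesssim\sigma_n|v|\qquad(v\in V).$$
So $K(\xi)V$ makes an angle $O(\sigma_n)$ with $\ker\Pi_n(\xi)$, which has the same dimension. Consequently $K(\xi)\big(\sigma_n\mathbb B+(V\cap\mathbb B)\big)$ is comparable to $(\sigma_n\Pi_n+I-\Pi_n)\mathbb B$. This proves (5.2) for $n+1$.

For $\omega\in\mathcal R_N$ put $g_\omega=R_N^2g_N$. The stopping rule, (5.2) and (2.1) give $[\Phi]_\omega\lesssim g_\omega$. By Lemma 7 the width is $\gtrsim R_Nh^2g_N\ge g_\omega$. We have $g_\omega\le h^4$. Also $g_\omega$, and each decoupling scale $R_n^2\lambda_n\sigma_n^3$ used above, is at least $h^{C_1}$ for suitable $C_1$.

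After taking the union over all the cubes, the weights are $O(h^{-2dp}v_N^{-\beta-C\varepsilon})$. Now $|\omega|\lesssim v_N$, and $g_\omega\le g_N$ implies
$$v_N^{-1}\le g_\omega^{-d/2-d\varepsilon},\qquad h^{-1}\le g_\omega^{-d\varepsilon}.$$
So the weights are $O(g_\omega^{-C\varepsilon}W(\omega,g_\omega))$. ∎

### 5.3 Near a variety

**Lemma 9.** *Assume Proposition 6 in dimension $d-1$. If $q$ has degree $O(1)$ and $\sup_Q|q|=1$, then $\{\xi\in Q:|q(\xi)|\le h\}$ is covered by an $h$-step.*

*Proof.* Put $t_j=h^{\varepsilon^{2j}}$. At each point of $Q$, some derivative of $q$, possibly of order zero, has size $\gtrsim1$. At a point of our set, consider the least $j$ for which some derivative of order $j$ exceeds $t_j$ in modulus. Then $j\ge1$. So the set is covered by $O(1)$ sets of the form
$$Z=\{\xi\in Q:|G(\xi)|\le s,\ |\nabla G(\xi)|\ge a\},$$
where $G$ is a derivative of $q$, $s=t_{j-1}$ and $a=s^{\varepsilon^2}$.

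Fix one such $Z$ and put $\rho=s^\varepsilon$ and $t=s^{1/2}$. Cover $Z$ by $O(\rho^{-d})$ cubes $\xi_0+\rho OQ$ with $\rho$-separated centres $\xi_0\in Z$. Here $O$ is orthogonal, and $Oe_d$ is the direction of $\nabla G(\xi_0)$.

The polynomial $z\mapsto G(\xi_0+aOz)/(a|\nabla G(\xi_0)|)$ has bounded coefficients. At $0$ its value is $O(s/a^2)$ and its gradient is $e_d$. By the implicit function theorem, its zero set in a fixed neighbourhood of $0$ is a graph whose derivatives of each fixed order are bounded. In the original coordinates, the part of $Z$ in our cube is within $O(s/a)$ of this graph.

Rescale by $\rho/a$ and take a Taylor polynomial of degree $O(1/\varepsilon)$. In the coordinates $(x,y)\in[-1,1]^{d-1}\times[-1,1]$ of our cube, we obtain
$$Z\subset\{|y-\psi(x)|\le t\},$$
where $\psi$ is a polynomial of bounded degree with bounded coefficients.

Let $\tilde\Phi(z)$ be $\rho^{-2}\Phi(\xi_0+\rho Oz)$ minus its affine part. It has bounded coefficients. Apply Proposition 6 in dimension $d-1$, at scale $t$, to
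$$\Psi(x)=\big(\psi(x),\tilde\Phi(x,\psi(x))\big)\in\mathbb R^{m+1}.$$
For each resulting box $\omega'$, let $L_{\omega'}$ be the tangent affine function of $\psi$ at its centre, and put
$$\omega=\{(x,y):x\in\omega',\ |y-L_{\omega'}(x)|\le C't\}.$$

For large $C'$, these boxes cover the part of $Z$ in the cube. They are admissible and have width $\gtrsim t$. On $A\omega$ we have $y=\psi(x)+O_A(t)$, and hence $\tilde\Phi(x,y)=\tilde\Phi(x,\psi(x))+O_A(t)$. It follows that
$$[\tilde\Phi]_\omega\lesssim t,\qquad N^{\tilde\Phi}_{At}(A\omega)\subset N^\Psi_{O_A(t)}(A\omega').$$
So the boxes decouple $\tilde\Phi$ at scale $t$ with weights $t^{-\varepsilon}\min(|\omega'|^{-1},t^{-(d-1)/2})^\beta$.

Return to the original coordinates and put $g_\omega=\rho^2t$. The volume of $\omega$ is $O(|\omega'|)$ and its width is $\gtrsim\rho t\ge g_\omega$. The union over cubes costs $\rho^{-dp}\le g_\omega^{-C\varepsilon}$. We therefore have an $h$-step. ∎

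### 5.4 Iteration

*Proof of Proposition 6.* By Lemmas 8 and 9, every normalized $\Phi$ has an $h$-step covering $Q$. Choose $h$ so that $h^{C_1}=\delta^\varepsilon$.

Give $Q$ the level $1$. Suppose a box $\omega$ has level $\lambda\ge\delta^{1-\varepsilon}$, width $\gtrsim\lambda$ and $[\Phi]_\omega\lesssim\lambda$. Rescale it to $Q$, divide $\Phi$ by $\lambda$, and apply an $h$-step. Give each child $\omega'$ the level $\lambda g_{\omega'}$. The width and flatness bounds persist. The decoupling holds at scale $\lambda h^{C_1}\ge\delta$, and hence at scale $\delta$.

After $O(1)$ generations, every terminal box has level $\lambda\in[\delta,\delta^{1-\varepsilon})$. Since $\min(x,y)\min(x',y')\le\min(xx',yy')$, its weight is $O(\lambda^{-C\varepsilon}W(\omega,\lambda))$.

Divide each terminal box into $n^d$ congruent boxes, where $n=\lceil(\lambda/\delta)^{1/2}\rceil\lesssim\delta^{-\varepsilon/2}$. By (2.1) these have flatness $O(\delta)$, and their width is $\gtrsim\lambda/n\gtrsim\delta$. The weights increase by at most $n^{dp}$. Renaming $\varepsilon$ completes the induction. ∎

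*Proof of Theorem 1.* Tile $Q$ by cubes of side $\rho\approx\delta^\varepsilon$. On any bounded dilate of one cube, a Taylor polynomial of degree $O(1/\varepsilon)$ approximates $\phi$ in $C^1$ to within $O(\delta^2)$. Rescale the cube to $Q$, divide the polynomial by $\rho^2$, and apply Proposition 6 at scale $c\delta/\rho^2$ with $c$ small.

The resulting boxes are $\delta$-flat for $\phi$ and lie in $2Q$. Their width is $\gtrsim\delta/\rho$, which exceeds $\delta$ for small $\delta$. The union rule gives the overlap bound and (b), after renaming $\varepsilon$.

To count the boxes, apply (b) with $p=p_d$ to modulations of one function with tiny spectrum, with random signs. Khintchine's inequality gives $(\#\mathcal R)^\gamma\lesssim\delta^{-d\gamma/2-\varepsilon}$. This completes (a).

The construction is a tree of depth $O(1)$. By the width and overlap bounds, each node has $O(\delta^{-d\varepsilon})$ children. Send each point of $Q$ down the tree, always choosing the first child that contains it. The set arriving at a leaf $\omega$ is a Boolean combination of $O(\delta^{-d\varepsilon})$ half-spaces. Up to a null set, it is therefore a disjoint union of $O(\delta^{-d^2\varepsilon})$ convex polytopes in $\omega$. These polytopes partition $Q$, and (c) follows from (b) and the triangle inequality. ∎

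### 5.5 The conjectures as stated

The conjectures in [6, 11] ask for a boundedly overlapping flat cover with $\ell^p$ constant $\delta^{-\varepsilon}(\#\mathcal R)^\gamma$. They do not require minimality, so we may add boxes until $\#\mathcal R\gtrsim\delta^{-d/2}$. Such additions are harmless to (a), whose upper bound on $\#\mathcal R$ is what gives this formulation its force.

In [6] the pieces are Fourier restrictions of one function. It suffices to add a tiling by $c\delta^{1/2}$-cubes to the partition in (c).

The statement $U(d)$ of [11] allows arbitrary pieces and requires width at least $\delta$. It is known for $d=1$, so assume $d\ge2$ and hence $p\le4$. Take a Sidon set $\mathcal S\subset\mathbb Z^d\cap[0,1/(10\delta)]^d$ of size $\approx\delta^{-d/2}$; one is obtained by writing the elements of a dense Sidon set of integers with $d$ digits. Add the cubes $10\delta s+\delta Q$, $s\in\mathcal S$, to $\mathcal R$.

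The sums of distinct unordered pairs of these cubes are disjoint. So they have $\ell^2(L^4)$ decoupling with constant $O(1)$, and by interpolation the same holds for $2\le p\le4$. Together with Theorem 1(b), this proves $U(d)$ for all $d$. The other two statements conjectured in [11], $Z(d)$ and $S(d)$, are shown there to follow.

## 6. Proof of Theorem 2

### 6.1 Sections of convex polynomials

Let $P$ have degree at most $k$ and be convex on a convex body $\Omega$. Suppose $P$ is within $t$ of an affine function on a segment $[\eta,\eta']\subset\Omega$. Markov's inequality gives
$$(\eta-\eta')\cdot\nabla^2P(\zeta)(\eta-\eta')\lesssim t\quad(\zeta\in[\eta,\eta']),\qquad\Delta(\eta,\eta')\lesssim t.\tag{6.1}$$
This applies whenever $\eta,\eta'\in S(\xi,t)$. Since $D\le\Delta$, we obtain the quasi-triangle inequality $\Delta(\eta,\eta')\lesssim\Delta(\eta,\xi)+\Delta(\xi,\eta')$. Moreover,
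$$\text{a $t$-packing in }S(\xi,Rt)\text{ has }O(R^d)\text{ points}\qquad(R\ge1).\tag{6.2}$$

To prove (6.2), note that the sections $S(\eta,ct)$ at the points of the packing are disjoint for small $c$. They lie in $S^*=S(\xi,CRt)$. Also $S^*\subset S(\eta,C'Rt)$, and by convexity this last set lies in the dilate of $S(\eta,ct)$ about $\eta$ by the factor $C'R/c$. Comparing volumes gives (6.2).

Let $\mathcal D(R)$ be the supremum of the best $\ell^2(L^p)$ decoupling constants for the caps $N^P_\delta(S(\xi,\delta))$, $\xi\in X$. The supremum is over all such $\Omega$ and $P$, all $\delta>0$, and all $\delta$-packings $X$ contained in some $S(\xi_0,R\delta)$. By (6.2), $\mathcal D(R)\lesssim R^{d/2}$.

**Proposition 10.** *For $2\le p\le p_d$ and $R\ge1$, we have $\mathcal D(R)\lesssim_{d,k,p,\varepsilon}R^\varepsilon$.*

All the sections $S(\xi,\delta)$ lie in $S(\xi_0,C_0R\delta)$, where $C_0=C_0(k)$. Replace $\Omega$ by this set. Subtract the tangent function at $\xi_0$, divide by $C_0R\delta$, and apply John's theorem. We may then assume that the configuration is *normalized*:
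$$\mathbb B\subset\Omega\subset d\,\mathbb B,\qquad0\le P\le1\text{ on }\Omega,\qquad\delta=1/(C_0R).$$
In particular $P$ lies in the compact set $\mathcal P=\{\deg P\le k,\ \sup_{\mathbb B}|P|\le1\}$.

### 6.2 Grouping caps by their tangent hyperplanes

**Lemma 11.** *Let $P_0\in\mathcal P$ and $\varepsilon,\sigma_*>0$. There are a neighbourhood $\mathcal U$ of $P_0$, a number $\delta_0>0$, and numbers $\sigma_0,\dots,\sigma_d\in(0,\sigma_*)$ with the following property. In every normalized configuration with $P\in\mathcal U$ and $\delta\le\delta_0$, the set $X$ can be partitioned into classes $X_{i,u}$, $0\le i\le d$, of $\Delta$-diameter at most $\sigma_i^{1/2}$, such that*
$$\Big\|\sum_{\xi\in X}f_\xi\Big\|_p\le\sum_{i=0}^d\sigma_i^{-\varepsilon}\Big(\sum_u\Big\|\sum_{\xi\in X_{i,u}}f_\xi\Big\|_p^2\Big)^{1/2}.$$

*Proof.* Let $Y=\{\xi:|\xi|\le d,\ \nabla^2P_0(\xi)\ge0\}$. Let $\mathcal T(\xi)$ be the tangent affine function of $P_0$ at $\xi$, viewed as a point of $\mathbb R^{d+1}$. Then $\Gamma=\mathcal T(Y)$ is compact and semialgebraic, of dimension at most $d$. For $L\in\Gamma$ define the compact contact set
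$$\mathcal C(L)=\{(\xi,P_0(\xi)):\xi\in Y,\ \mathcal T(\xi)=L\}.$$
By compactness of $Y$, an open set containing $\mathcal C(L)$ also contains $\mathcal C(L')$ for all $L'\in\Gamma$ near $L$.

*Step 1: stratification.* There are closed semialgebraic sets
$$\Gamma=\Gamma_d\supset\dots\supset\Gamma_0\supset\Gamma_{-1}=\emptyset,\qquad\dim\Gamma_i\le i,$$
with two properties. First, $W_i=\Gamma_i\setminus\Gamma_{i-1}$ is a smooth $i$-manifold or is empty. Second, through every $\xi\in Y$ with $\mathcal T(\xi)\in W_i$ there is a smooth local section of $\mathcal T$ over $W_i$.

To construct $\Gamma_{i-1}$, take the closure of the set where $\Gamma_i$ is not a smooth $i$-manifold. Partition the preimage in $Y$ of the remainder into finitely many smooth semialgebraic manifolds. Add the closures of the sets of critical values of $\mathcal T$ on these manifolds. The semialgebraic Sard theorem [4] shows that the result has dimension less than $i$. Over its complement these maps are submersions, so they have local sections.

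*Step 2: contact is nondegenerate along each stratum.* Let $u\mapsto L_u$ be a chart of $W_i$ with $i\ge1$, and put $\ell(u,\xi,\tau)=\tau-L_u(\xi)$. Let $\zeta=(\xi,P_0(\xi))\in\mathcal C(L_{u_0})$. Choose a section $\eta(u)$ with $\eta(u_0)=\xi$, and put $H=\nabla^2P_0(\xi)$. Taylor's theorem gives
$$\ell(u,\zeta)=\tfrac12H(\eta(u)-\xi)\cdot(\eta(u)-\xi)+O(|u-u_0|^3).$$
Thus at $(u_0,\zeta)$,
$$\ell=0,\qquad\nabla_u\ell=0,\qquad\nabla_u^2\ell=(\nabla\eta)^*H\,\nabla\eta\ge0.\tag{6.3}$$

This Hessian is positive definite. Indeed, if $w$ is in its kernel, then $H\partial_w\eta=0$ because $H\ge0$. So the affine function $\partial_wL_u$ has zero gradient. It vanishes at $\xi$ by (6.3), so it is zero. Since $u\mapsto L_u$ is an immersion, $w=0$.

*Step 3: decoupling along the strata.* We treat $i=0,1,\dots,d$ in order. Suppose finitely many open sets covering $\Gamma_{i-1}$ have been chosen. The uncovered part $K_i$ of $\Gamma_i$ is a compact subset of $W_i$.

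Let $i\ge1$ and $L_{u_0}\in K_i$. Cover $\mathcal C(L_{u_0})$ by finitely many small balls $O_\alpha$. By Step 2, we can choose these balls and positive definite matrices $A_\alpha$ so that
$$\|A_\alpha^{-1/2}\nabla_u^2\ell(u,\zeta)A_\alpha^{-1/2}-I\|\le\kappa\qquad(\zeta\in O_\alpha,\ u\text{ near }u_0).$$
Here $\kappa$ comes from Lemma 4 with $\varepsilon/2$ in place of $\varepsilon$. Take $\chi_\alpha\in C_c^\infty(O_\alpha)$ with sum $1$ on an open set $O\supset\mathcal C(L_{u_0})$.

Choose $c>0$ so that the bound above holds for $u$ in each parallelepiped $u_0+cA_\alpha^{-1/2}[-1,1]^i$. Then choose a compact neighbourhood $U$ of $u_0$ inside all these parallelepipeds, with $\mathcal C(L_u)\subset O$ for $u\in U$. Finitely many such $U$ cover $K_i$.

For small $\sigma$, take a maximal $\sigma$-separated set in each $U$. For each net point $u$, let $E_{i,u}$ be the open $\sigma^2$-neighbourhood of
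$$\bigcup\{\mathcal C(L_{u'}):u'\in U,\ |u'-u|\le\sigma\}.$$
By (6.3), on $E_{i,u}$ we have $\ell(u,\cdot)=O(\sigma^2)$ and $\nabla_u\ell(u,\cdot)=O(\sigma)$.

Suppose $\operatorname{spec}F_u\subset E_{i,u}$. Split each $F_u$ using the multipliers $\chi_\alpha$, which are bounded on $L^p$. For each $U$ and $\alpha$, apply the $\ell^2$ case of Lemma 4 to $c^{-2}\ell$ on the corresponding parallelepiped. This gives a constant $O(\sigma^{-\varepsilon/2})$, with implicit constant independent of $\sigma$. For $\sigma=\sigma_i$ small enough, therefore,
$$\Big\|\sum_uF_u\Big\|_p\le\sigma_i^{-\varepsilon}\Big(\sum_u\|F_u\|_p^2\Big)^{1/2},\tag{6.4}$$
where $u$ runs over all the nets.

For $i=0$, index the finite set $K_0$ by $u$, and let $E_{0,u}$ be a bounded open neighbourhood of $\mathcal C(L_u)$. Then (6.4) follows from the triangle inequality for small $\sigma_0$.

Every point of $K_i$ now has an open neighbourhood $\mathcal V\subset\mathbb R^{d+1}$ and a label $(i,u)$ such that:

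* $\mathcal V$ lies within $O(\sigma_i)$ of $L_u$;
* $\mathcal C(L)\subset E_{i,u}$ for every $L\in\Gamma\cap\overline{\mathcal V}$.

Add a finite subcover of $K_i$ to the chosen open sets. At the end we have a finite labelled open cover of $\Gamma$.

*Step 4: nearby polynomials.* Consider normalized configurations with $P_n\to P_0$ and $\delta_n\to0$. Suppose $\xi_n\in\Omega_n$ converges to $\xi$, and that points $\zeta_n\in N^{P_n}_{\delta_n}(S(\xi_n,\delta_n))$ converge to $(\eta,\tau)$. Then $\tau=P_0(\eta)$ and $[\xi,\eta]\subset Y$.

By (6.1), the nonnegative form $\nabla^2P_0$ vanishes on $\eta-\xi$ along this segment. Hence $(\nabla^2P_0)(\eta-\xi)=0$ there. It follows that $\mathcal T(\eta)=\mathcal T(\xi)$, so $(\eta,\tau)\in\mathcal C(\mathcal T(\xi))$.

By compactness, the following holds for $P$ close to $P_0$ and $\delta$ small. The tangent function of $P$ at any $\xi\in\Omega$ lies in one of the sets $\mathcal V$. Whenever it lies in a set labelled $(i,u)$, the whole cap $N^P_\delta(S(\xi,\delta))$ lies in $E_{i,u}$.

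Assign each $\xi\in X$ to one such label. The desired inequality follows from (6.4). Two points in one class satisfy
$$\Delta(\xi,\xi')=(\nabla P(\xi)-\nabla P(\xi'))\cdot(\xi-\xi')=O(\sigma_i).$$
The implicit constant was fixed before $\sigma_i$ was chosen, so we may arrange that this is at most $\sigma_i^{1/2}$. ∎

*Proof of Proposition 10.* Choose $\sigma_*$ so that $C_0\sigma_*^{1/2}\le\frac12$ and $(d+1)C_0^{4\varepsilon}\sigma_*^\varepsilon\le1$. Cover $\mathcal P$ by finitely many neighbourhoods from Lemma 11. We obtain a finite set $\Sigma\subset(0,\sigma_*)$ and a number $R_0$ such that
$$\mathcal D(R)\le(d+1)\max_{\sigma\in\Sigma}\sigma^{-\varepsilon}\,\mathcal D(C_0\sigma^{1/2}R)\qquad(R\ge R_0).$$
Enlarge $R_0$ so that all the arguments on the right are at least $1$. Since $\mathcal D$ is bounded on $[1,R_0]$, induction over dyadic ranges of $R$ gives $\mathcal D(R)\lesssim R^{4\varepsilon}$. ∎

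### 6.3 Smooth convex functions

For smooth $\phi$ and $t\lesssim1$ we have the following substitute for (6.1):
$$\eta,\eta'\in S(\xi,t)\quad\Longrightarrow\quad\Delta(\eta,\eta')\lesssim t^{1-\varepsilon}.\tag{6.5}$$
Indeed, $g(s)=D(\xi,\eta+s(\eta'-\eta))$ satisfies $|g|\le t$ on $[0,1]$ and has bounded derivatives of each order. The interpolation inequality for derivatives gives $|g'|\lesssim t^{1-\varepsilon}$. Finally, $\Delta(\eta,\eta')=g'(1)-g'(0)$.

Cover $\Omega$ by $O(\delta^{-d\varepsilon})$ grid cubes $I$ of side $\delta^\varepsilon$. For each $I$ there is a polynomial $P_I$ of degree $O(1/\varepsilon)$ that is convex on $\Omega\cap2I$ and within $O(\delta^2)$ of $\phi$ in $C^2$ there. It is obtained by adding a multiple of $\delta^2|\xi|^2$ to a Taylor polynomial. Fourier restriction to $I\times\mathbb R$ is bounded on $L^p$, so it suffices to decouple the restrictions of the $f_\xi$ to one cube $I$.

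For each $\xi\in X$ whose section meets $I$, choose $\eta_\xi\in S(\xi,\delta)\cap I$. By (6.1), the restricted cap lies in the cap of $P_I$ at $\eta_\xi$ at scale $C_2\delta$, for some constant $C_2$. Join $\xi$ and $\xi'$ by an edge if $\Delta_{P_I}(\eta_\xi,\eta_{\xi'})<C_2\delta$.

Repeated use of (6.5) shows that the neighbours of a fixed $\xi$ have $\Delta$-diameter $O(\delta^{1-4\varepsilon})$. Apply (6.2) to the approximating polynomial in each grid cube. It follows that the graph has degree $O(\delta^{-5d\varepsilon})$.

Colour the graph properly with $O(\delta^{-5d\varepsilon})$ colours. In each colour class, the points $\eta_\xi$ form a $C_2\delta$-packing for $P_I$. Proposition 10 applies to each class with $R\lesssim\delta^{-1}$. Summing over colours and cubes, and renaming $\varepsilon$, proves Theorem 2. ∎

## 7. Affine restriction

**Lemma 12.** *Suppose a smooth real function $\phi$ is within $\delta$ of an affine function on a convex subset $\theta$ of its compact domain. Then $|\theta|^2|\det\nabla^2\phi(\xi)|\lesssim\delta^{d-\varepsilon}$ for every $\xi\in\theta$.*

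*Proof.* Assume $|\theta|>0$ and let $\theta'=\xi+\delta^\varepsilon(\theta-\xi)\subset\theta$. On $\theta'$, the Taylor polynomial at $\xi$ of degree $O(1/\varepsilon)$ is within $O(\delta)$ of an affine function. Choose a box $\omega=c+TQ$ with $\omega\subset\theta'\subset C\omega$. By (2.1), $\|T^*\nabla^2\phi(\xi)T\|\lesssim\delta$. Taking determinants gives $\delta^{2d\varepsilon}|\theta|^2|\det\nabla^2\phi(\xi)|\lesssim\delta^d$. Rename $\varepsilon$. ∎

*Proof of Corollary 3.* Let $p=p_d$, so that $\gamma=1/(d+2)$. Put $\delta=1/R$ and $w=|\det\nabla^2\phi|^\gamma$. By modulation, assume that $B_R$ is centred at $0$. Choose a Schwartz function $\psi$ with $|\psi|\ge1$ on $[-1,1]$ and $\operatorname{spec}\psi\subset[-1,1]$.

Write $f=\sum f_\theta$, where the $f_\theta$ have disjoint supports and $f_\theta$ vanishes outside $\theta$. In (a), the sets $\theta$ are the sections at a maximal $\delta$-packing. In (b), they are the boxes of Theorem 1. The function $F_\theta=\psi(\delta t)Ef_\theta$ has spectrum in $N^\phi_\delta(\theta)$. Hausdorff–Young, Hölder, Plancherel and Lemma 12 give
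$$\|F_\theta\|_p\lesssim(\delta|\theta|)^\gamma\delta^{-1/2}\|f_\theta w\|_{L^2(d\xi)}\lesssim\delta^{\gamma+\frac d2\gamma-\frac12-\varepsilon}\|f_\theta\|_{L^2(\mu)}=\delta^{-\varepsilon}\|f_\theta\|_{L^2(\mu)}.$$
Theorem 2 now gives the local estimate in (a). Since $\|f_\theta\|_{L^2(\mu)}\lesssim|\theta|^\gamma\|f_\theta\|_{L^p(\mu)}$, the weighted inequality in Theorem 1(b) gives (b).

For the global estimate, put $K=E1$. We claim that $|K(z)|\lesssim|z|^{-c}$ for some $c>0$ and large $z=(x,t)$. Let $\lambda=|z|^{-1/4}$ and tile by cubes of side $\lambda$. Cubes meeting $\partial\Omega$ contribute $O(\lambda)$. Cubes on which $\det\nabla^2\phi=O(\lambda)$ contribute $O(\lambda^\gamma)$. Replacing $w$ by a constant on each remaining cube costs a further $O(\lambda^\gamma)$.

On a remaining cube, convexity gives a coordinate $i$ with $\partial_i^2\phi\gtrsim\lambda$ throughout. If $|t|\gtrsim|z|$, apply van der Corput's lemma in that coordinate. Otherwise integrate by parts in a coordinate for which $|x_i|$ is largest. The total contribution is $O(\lambda^{-3/2}|z|^{-1/2})=O(|z|^{-1/8})$. This proves the claim.

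Write $K=\sum_{j\ge0}K\chi_j$ using smooth dyadic cutoffs, with $\chi_j$ supported in $|z|\lesssim2^j$ and $\|\hat\chi_j\|_1\lesssim1$. If $g_1,g_2$ are supported in balls of radius $2^j$, the dual of the local estimate gives
$$|\langle K*g_1,g_2\rangle|\lesssim2^{j\varepsilon}\|g_1\|_{p_d'}\|g_2\|_{p_d'}.$$
Fourier inversion of $\chi_j$ gives the same bound for $K\chi_j$. Summing over balls, convolution with $K\chi_j$ has $L^{p_d'}\to L^{p_d}$ norm $O(2^{j\varepsilon})$. By the claim, its $L^1\to L^\infty$ norm is $O(2^{-cj})$.

For any $p>p_d$, interpolation with $\varepsilon$ small gives summable $L^{p'}\to L^p$ norms. Convolution with $K$ is $EE^*$, so $E:L^2(\mu)\to L^p(\mathbb R^{d+1})$ is bounded. ∎
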